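# The box problem for the focusing nonlinear Schrödinger equation at long times: soliton condensate and Talbot revivals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the small-dispersion focusing nonlinear Schrödinger (NLS) equation with rectangular initial data, at times that grow as the dispersion parameter $\varepsilon$ tends to zero. El, Khamis and Tovbis described the first collision of the two dam break flows in this problem and suggested that the later evolution produces a gas of coherent structures. We determine at which times $t=o(\varepsilon^{-3})$ the solution has the macroscopic characteristics of a uniform gas. Let $T=2L^2/(\pi\varepsilon)$, where $2L$ is the width of the box. If $|t-rT|\to\infty$ for every rational $r$, the mean intensity becomes uniform and every macroscopic piece of the wave field has the Weyl spectrum of the bound state soliton condensate. This covers the whole window $1\ll t\ll\varepsilon^{-1}$, and the relaxation rate is of exact order $1/t$ up to $t\sim\varepsilon^{-1/3}$. Near every positive rational multiple of $T$ the uniform state is lost: the pulse contracts and its mean intensity vanishes at the edges, as in the original dam break flow. The proofs use the exact initial data and no random phase assumption.

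## I. Introduction

One of the simplest ways to generate large-amplitude waves in the focusing NLS equation

$$i\varepsilon\psi_t+\tfrac12\varepsilon^2\psi_{xx}+|\psi|^2\psi=0,\qquad 0<\varepsilon\ll1,\tag{1}$$

is to start from a box,

$$\psi(x,0)=q\ \text{ for }|x|<L,\qquad \psi(x,0)=0\ \text{ for }|x|>L.\tag{2}$$

Each edge emits a modulated single-phase wave train, a dispersive dam break flow [1]. Jenkins and McLaughlin [2] justified this picture up to the second breaking curve. El, Khamis and Tovbis [3] constructed the two-phase modulation solution for the collision of the two flows and showed that it contains rogue waves. Focusing dam break flows have since been observed in water tanks [4].

These theories concern times independent of $\varepsilon$. It was proposed in [3] that for $1\ll t\ll\varepsilon^{-1}$ the solution turns into a gas of ever higher genus, and the limiting distribution of its spectrum was posed as a question.

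A candidate answer appeared later. Gelash *et al.* [5] found numerically that developed modulational instability is well modelled by multisolitons with the eigenvalues of a wide box and random phases. El and Tovbis [6] identified their spectral density, the Weyl distribution, with that of the bound state soliton condensate. Random phases are assumed there because different solitons rotate at different frequencies [5, 7]. Rigorous constructions of gases and condensates, such as [8, 9], start from prescribed multisoliton data. We know of no published theorem describing the solution of (1), (2) inside the box as $\varepsilon\to0$ and $t\to\infty$.

We show here that the condensate does form, and that it is later destroyed and restored repeatedly, according to an arithmetic rule.

The substitution $\psi=q\tilde\psi(x/L,qt/L)$, $\tilde\varepsilon=\varepsilon/(qL)$ allows us to take $q=L=1$. By $\psi$ we mean the global $L^2$ solution [10], which is even in $x$ and has mass $2$. Put

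$$T=\frac2{\pi\varepsilon},\qquad s=\frac tT,\qquad M_-(x,t)=\int_{-\infty}^x|\psi|^2dy,\qquad M_+=2-M_-.$$

The distance from the uniform profile is measured by

$$\Delta(t)=\sup_x|M_-(x,t)-M_-(x,0)|.$$

The Weyl distribution is the measure on the segment $\Sigma=[0,i]$ given by

$$d\mu=\frac{\eta\,d\eta}{\pi\sqrt{1-\eta^2}},\qquad \lambda=i\eta .$$

Throughout, $\varepsilon$ is sufficiently small, and the positive constants $C,c$ are absolute unless stated otherwise.

**Theorem 1.** *Let $\varepsilon\to0$ along a sequence, and let $t=t_\varepsilon\ge0$.*

*(a) Suppose that $\varepsilon^3t\to0$ and that $|t-rT|\to\infty$ for every rational $r\ge0$. Then $\Delta(t)\to0$. Moreover, for every interval $I\subset[-1,1]$, the Zakharov–Shabat eigenvalues $\zeta_j$ of the potential $\psi(\cdot,t)\mathbf 1_I$ satisfy*

$$\varepsilon\sum_j\delta_{\zeta_j}\to|I|\,\mu\quad\text{vaguely in the upper half-plane }\mathbb C^+.\tag{3}$$

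*(b) Suppose that $t-rT\to\tau\in\mathbb R$, with $r\ge0$ rational and $(r,\tau)\ne(0,0)$. Then*

$$\lim_{\xi\downarrow0}\ \frac1\xi\,\limsup_{\varepsilon\to0}\int_{|x|>1-\xi}|\psi(x,t)|^2dx=0.\tag{4}$$

*In particular, no subsequence of $|\psi|^2$ converges weakly to the uniform profile.*

Thus, for times bounded away from zero and of order $o(\varepsilon^{-3})$, the non-resonance condition in (a) is necessary and sufficient for $\Delta(t)\to0$. For $t=sT$ with $s>0$ fixed, it says that $s$ is irrational.

**Theorem 2.** *For every $t\ge0$ and every irreducible fraction $p/b$,*

$$\Delta(t)\le C\Big(\frac1b+\varepsilon b+|bs-p|^{1/2}+(\varepsilon bs)^{1/2}\Big).\tag{5}$$

*For $C\le t\le c/\varepsilon$,*

$$\frac ct-C\varepsilon\log\frac1\varepsilon\le\Delta(t)\le C\Big(\frac1t+\sqrt{\varepsilon t}\Big).\tag{6}$$

**Theorem 3.** *For all $t\ge0$ and $0\le\xi\le2$,*

$$\int_{1-\xi}^2M_+(x,t)\,dx\le\frac{\xi^2}2+C\varepsilon\log\frac1\varepsilon.\tag{7}$$

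*Hence, along any sequence of times, every weak limit of $|\psi|^2dx$ has mass $2$, is supported in $[-1,1]$, and has second moment at most the initial value $2/3$. In case (b) of Theorem 1 the second moment is strictly smaller.*

Rational times are familiar from the Talbot effect and from quantum revivals in a square well [11, 12]. For the NLS equation on a circle at fixed dispersion, they are inherited from the linear flow [13]. Soliton bound states with commensurate frequencies are periodic in time, up to a phase [14, 15]. The present problem is posed on the line, is strongly nonlinear, and has no such exact periodicity. What revives is the depleted edge of the dam break flow.

Our approach does not follow the breaking curves. Relaxation comes from a maximum principle for the Jost solutions and an uncertainty principle for quadratic phases. The algebraic step in the latter is the Vandermonde argument used by Donoho and Stark [16]. Revivals come from a Coulomb gas estimate of Lax–Levermore type [17]. In it we move the poles onto contours using several interpolants of the residues, a device taken from [18, 19].

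Section II collects the scattering theory. Section III proves Theorem 1(a) and the upper bounds in Theorem 2. Section IV proves the remaining statements, and Section V contains conclusions. Two lemmas are proved in the Appendices.

## II. Jost solutions, scattering data and the eigenvalue lattice

For $\lambda\in\mathbb C^+$, let $\phi_\pm=m_\pm e^{\pm i\lambda x/\varepsilon}$ solve the Zakharov–Shabat system [20]

$$\varepsilon\phi_x=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix}\phi,\qquad m_-(-\infty)=\binom10,\quad m_+(+\infty)=\binom01 .$$

The eigenvalues are the zeros of $a(\lambda)=\det(m_-,m_+)$.

We need only $\psi\in L^2$. Indeed,

$$m_{-,1}(x)=1-\varepsilon^{-2}\iint_{y'<y<x}\psi(y)\bar\psi(y')e^{2i\lambda(y-y')/\varepsilon}m_{-,1}(y')\,dy'dy,$$

and the $k$-th term of the Volterra series is at most $(\|\psi\|_2^2/(2\varepsilon\operatorname{Im}\lambda))^k/k!$. So $m_-$ is analytic in $\lambda$ and continuous in $\psi$. For $\lambda=iy$, $y\to\infty$, the kernel is a multiple of an approximate identity. Also $\varepsilon\partial_x\|m_-\|^2=-4\operatorname{Im}\lambda\,|m_{-,2}|^2$. These facts and their mirror images give

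$$\|m_\pm\|\le1,\qquad y\big(1-m_{-,1}(iy)\big)\to\frac{M_-}{2\varepsilon},\qquad y\big(1-m_{+,2}(iy)\big)\to\frac{M_+}{2\varepsilon}.\tag{8}$$

We write $G(\lambda,\zeta)=\log|(\lambda-\bar\zeta)/(\lambda-\zeta)|$ for the Green function of $\mathbb C^+$. Its integral over the line $\operatorname{Im}\lambda=y$ is $2\pi\min(y,\operatorname{Im}\zeta)$, and $yG(iy,\zeta)\to2\operatorname{Im}\zeta$. The Riesz representation [21] and Fatou's lemma therefore give, for every superharmonic $U\ge0$ in $\mathbb C^+$,

$$\int_{\mathbb R}U(u+iy)\,du\le\pi\liminf_{y'\to\infty}y'U(iy').\tag{9}$$

Now introduce

$$\lambda=i\cos\theta,\qquad\nu=\sin\theta,\qquad z=X+iY=\frac1\pi\Big(\frac{2\sin\theta}\varepsilon+\theta\Big),\qquad|\operatorname{Re}\theta|<\frac\pi2 .$$

The map $\theta\mapsto z$ is univalent, since its derivative has positive real part on a convex domain. Its image $\mathcal D$ contains the strip $|X|<Z$, where $Z=T+\frac12$. Analytic functions of $\lambda\in\mathbb C^+$ become even analytic functions on $\mathcal D$. The interval $(-Z,Z)$ corresponds to $\Sigma\setminus\{0\}$, and each half $\pm Y>0$ of $\mathcal D$ corresponds to $\mathbb C^+\setminus\Sigma$.

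The scattering coefficients of the box [2] are $a=e^{2i\lambda/\varepsilon}\sin(\pi z)/\nu$ and $-\sin(2\nu/\varepsilon)/\nu$. Thus the eigenvalues $\lambda_n=i\eta_n$ are simple and sit exactly at the integers $z=n$, $1\le n<Z$. The second coefficient equals $(-1)^n$ there. At time $t$ the function $a$ is unchanged, and

$$\phi_-(\lambda_n)=(-1)^ne^{i\vartheta(n)}\phi_+(\lambda_n),\qquad\vartheta(z)=\frac{2t\lambda^2}\varepsilon=\pi s\Big(z-\frac\theta\pi\Big)^2-\frac{2t}\varepsilon.\tag{10}$$

This law is classical for Schwartz data [20]. It extends to the box by approximation, because the flow and the Jost solutions are continuous in $L^2$ and the zeros are simple.

With $\eta=\cos\theta$, differentiation in $z$ gives

$$\vartheta'=\frac{4\pi t\,\eta\sin\theta}{2\eta+\varepsilon},\qquad\alpha:=\frac{\vartheta''}{2\pi}=s\Big[1-\varepsilon\,\frac{4+4\eta^2+6\varepsilon\eta+\varepsilon^2}{(2\eta+\varepsilon)^3}\Big].\tag{11}$$

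Let $S(z_0,R)$ denote the closed square with centre $z_0$ and half-side $R$. For $z_0\in(-Z,Z)$ put $d=Z-|z_0|$. On the disc $|z-z_0|<d$ we have $|\sin\theta|\le\pi\varepsilon|z|/2\le2$, so $\theta$ is bounded. Cauchy's estimates applied to (10) then give

$$|\alpha-s|\le CsZ/d^2,\qquad|\alpha'|\le CsZ/d^3\qquad\text{on }S(z_0,d/2).\tag{12}$$

Finally, let

$$h=\operatorname{Im}\lambda-|\operatorname{Im}\nu|=\cos(\operatorname{Re}\theta)\,e^{-|\operatorname{Im}\theta|}.$$

This function vanishes on $\mathbb R$ and at infinity, equals $\operatorname{Im}\lambda$ on $\Sigma$, and is $\frac12$-Hölder in $\lambda$. It satisfies $-\nabla^2h=2\pi\mu$, so it is the Green potential of $\mu$. Also $h(iy)\sim1/(2y)$, and $\varepsilon\log|a|\to-2h$ locally uniformly off $\Sigma$.

## III. Formation of the soliton condensate

### A. Maximum principle

Fix $x\in[-1,1]$, put $\sigma_\pm=(1\mp x)/2$, and define

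$$V=\max_\pm\big\{\log\|m_\pm\|+2\sigma_\pm h/\varepsilon\big\},\qquad V_*=\max(0,\sup V).$$

The function $V$ is continuous, subharmonic off $\Sigma$, and at most $2h/\varepsilon$. Hence a positive supremum is attained on $\Sigma$, and

$$V\le V_*\,\omega,\tag{13}$$

where $\omega$ is the harmonic measure of $\Sigma$ in $\mathbb C^+\setminus\Sigma$.

For $y>1$ we have $\omega(iy)=\frac2\pi\arcsin(1/y)$. Letting $y\to\infty$ in (13) and using (8), we get $M_\pm\ge1\mp x-4\varepsilon V_*/\pi$. Since $M_-+M_+=2$ and $M_-$ is monotone,

$$\Delta(t)\le\frac4\pi\,\varepsilon\sup_{|x|\le1}V_*.\tag{14}$$

To estimate $V_*$, consider $F_\pm=e^{-i\lambda/\varepsilon}\phi_\pm$ as functions of $z$. By (10) and the inequality $2|\operatorname{Im}\nu|/\varepsilon\le\pi|Y|$,

$$F_-(n)=e^{i(\vartheta(n)+\pi n)}F_+(n)\quad(0<|n|<Z),\qquad\log\|F_\pm\|\le V+\pi\sigma_\pm|Y|.\tag{15}$$

At a real point there is equality for the sign that realises the maximum in the definition of $V$. We call this sign *active*.

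In the $z$-plane, $\omega$ is at most the harmonic measure of $(-Z,Z)$ in a half-plane. Therefore

$$\omega\le1-\frac1\pi\arctan\frac{|Y|}{Z-|X|}\le1-\frac{|Y|}{2\pi d}\qquad\text{on }S(z_0,d/2).\tag{16}$$

The exponential types in (15) add up to $\pi$. By (13) and (16), a positive $V_*$ lowers this sum. The following lemma, proved in Appendix A, shows that a sufficiently non-resonant quadratic phase forbids such a lowering.

**Lemma 1.** *There is an absolute constant $K$ with the following property. Let $p/b$ be irreducible, $0<\delta\le1$, $\delta b\ge K$, $R=Kb/\delta$ and $z_0\in\mathbb R$. Let $f_\pm$ and $\Phi$ be analytic on $S=S(z_0,R)$, with $\Phi$ real on the real axis. Suppose that on $S$:*

1. *$|f_\pm|\le e^{\pi u_\pm|Y|}$, where $u_\pm\ge0$ and $u_++u_-\le1-\delta$;*
2. *$f_-(n)=e^{i\Phi(n)}f_+(n)$ at all nonzero integers;*
3. *$|\Phi''/2\pi-p/b|\le\delta/(6R)$.*

*Then $|f_\pm(z_0)|\le e^{-b}$.*

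### B. Up to the Talbot scale ($t=O(\varepsilon^{-1})$)

Suppose that $V_*=vZ>0$ is attained at $z_0\in(-Z,Z)$. Put $\delta=V_*/(2\pi^2d)\ge v/(2\pi^2)$. By (13), (15) and (16),

$$\log\|F_\pm\|\le V_*+\pi(\sigma_\pm-\delta)|Y|\qquad\text{on }S(z_0,d/2),$$

with equality at $z_0$ for the active sign. For that sign, the sub-mean value property forces $\sigma\ge\delta$.

Let $\mathbf e$ be the unit vector along the active $F(z_0)$, and set $f_\pm=e^{-V_*}\mathbf e^*F_\pm$ and $\Phi=\vartheta+\pi z$. Conditions 1 and 2 of Lemma 1 hold on $S(z_0,d/2)$, with $u=\sigma-\delta$ for the active sign and $u=\sigma$ for the other.

Assume that $v$ exceeds a large multiple of the bracket in (5). Then $\delta b\ge K$ and $R=2\pi^2Kbd/(vZ)\le d/2$. By (12),

$$\Big|\alpha-\frac pb\Big|\le\frac{Z^2}{bd^2}\Big(|bs-p|+\frac{Cbs}Z\Big)\le\frac{v^2Z^2}{24\pi^4Kbd^2}=\frac\delta{6R}.$$

Lemma 1 now gives $1\le e^{-b}$, which is false. So $\varepsilon V_*$ is bounded by a multiple of the bracket, and (14) proves (5). Taking $p=1$, $b=\lceil1/s\rceil$ gives the upper bound in (6).

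Next assume the hypotheses of Theorem 1(a), with $s\le s_0$. Fix a small $\kappa>0$. Dirichlet's approximation theorem gives an irreducible $p/b$ with $b\le\kappa/\varepsilon$ and $|bs-p|\le\varepsilon/\kappa$. Then $|t-(p/b)T|\le2/(\pi\kappa)$.

If $b$ stayed bounded along a subsequence, $p/b$ would take finitely many values, contradicting non-resonance. Hence $b\to\infty$, and

$$\limsup\,\varepsilon\sup_xV_*\le C(\kappa+\sqrt{\kappa s_0}).$$

Since $\kappa$ is arbitrary,

$$\varepsilon\sup_{|x|\le1}V_*\to0.\tag{17}$$

### C. Beyond the Talbot scale ($\varepsilon^{-1}\ll t\ll\varepsilon^{-3}$)

By passing to subsequences, it remains to prove (17) when $s\to\infty$ and $\varepsilon^2s\to0$. Now $\alpha$ varies along the spectrum and is resonant only on a small set. We use a barrier to keep the maximum off that set.

Suppose that $V_*\ge2vZ$ along a subsequence, for some $x=x_\varepsilon$ and a fixed $v\in(0,1)$. In this subsection constants may depend on $v$. Put

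$$\delta=\frac v{4\pi^2},\qquad Q=\frac\kappa{\varepsilon\sqrt s}\to\infty,\qquad\mathcal I=\{X\in(-Z,Z):\ \eta\ge v/\pi\},$$

where $\kappa=\kappa(v)$ is small. For $z_0\in\mathcal I$ we have $d\ge cZ$, so (12) gives $|\alpha'|\le Cs\varepsilon^2$ on $S(z_0,d/2)$.

*The resonant set.* Let $E$ consist of those $X\in\mathcal I$ at which $|\alpha(X)-p/b|\le1/Q$ for some fraction with $b\le K/\delta$. By (11), $s\varepsilon\le d\alpha/d\eta\le Cs\varepsilon$ on $\mathcal I$. Hence $E$ is a union of $O(1+s\varepsilon)$ intervals. Their total length in the variable $\eta$ is

$$O\Big(\frac{1+s\varepsilon}{Qs\varepsilon}\Big)=O(s^{-1/2}+\varepsilon s^{1/2})=o(1).$$

Since $|dX/d\eta|\le CZ(1-\eta^2)^{-1/2}$, it follows that $|E|=o(Z)$.

We also have $Q(1+s\varepsilon)=o(Z)$, so we can choose $\ell$ with $Q\ll\ell\ll Z/(1+s\varepsilon)$. Let $X_1,\dots,X_J$ be a maximal $\ell$-separated subset of $E$. Then $J\ell\le C(1+s\varepsilon)\ell+|E|=o(Z)$.

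*The barrier.* Define

$$P(z)=4\pi\ell\sum_{j=1}^J\log\left|\frac{X-X_j+i(|Y|+\ell+Z)}{X-X_j+i(|Y|+\ell)}\right|\ \ge0.$$

It is harmonic for $Y\ne0$. For the $k$-th nearest point $X_j$ to a given $X$ we have $|X-X_j+i\ell|\ge k\ell/3$. Hence

$$P\le4\pi\int_0^{J\ell}\log\Big(1+\frac{3Z}u\Big)du=o(Z),$$

and the second derivatives of $P$ are $O(1/\ell)$ in each half-plane. Furthermore,

$$\beta(X):=\frac1\pi P_Y(X+i0)\le\frac{4J\ell}Z-4\sum_j\frac{\ell^2}{(X-X_j)^2+\ell^2}.$$

So $\beta\le o(1)$ everywhere, and $\beta\le-2+o(1)$ on $E$.

*The contradiction.* As in Section III A, $V-P$ attains its maximum $W\ge vZ$ at a real point $z_0$, and $V-P\le W\omega$. Since $V\le2\eta/\varepsilon\le\pi Z\eta$ on the real axis, $z_0\in\mathcal I$. Put $\delta_0=W/(2\pi^2d)\ge2\delta$. On $S(z_0,d/2)$,

$$\log\|F_\pm\|\le W+P(z_0)+P_X(z_0)(X-z_0)+\pi\big(\sigma_\pm-\delta_0+\beta(z_0)\big)|Y|+\frac{C|z-z_0|^2}\ell,$$

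with equality at $z_0$ for the active sign. Averaging over small circles shows that $u:=\sigma-\delta_0+\beta(z_0)\ge0$ for that sign. Thus $\beta(z_0)\ge-1$, so $z_0\notin E$. Also $u\le\sigma-\delta$. For the other sign we take $u=\sigma$.

Choose an irreducible $p/b$ with $b\le Q$ and $|b\alpha(z_0)-p|\le1/Q$. Since $z_0\notin E$, we have $\delta b>K$. Moreover $R=Kb/\delta=O(Z/\sqrt s)\le d/2$. On $S(z_0,R)$,

$$\Big|\alpha-\frac pb\Big|\le\frac1{bQ}+Cs\varepsilon^2R\le\frac1b\Big(\frac1Q+\frac{CK\kappa^2}\delta\Big)\le\frac{\delta^2}{6Kb}=\frac\delta{6R},$$

provided $\kappa$ was chosen small enough. Lemma 1 therefore applies to

$$f_\pm=\exp\big(-W-P(z_0)-P_X(z_0)(z-z_0)-2CR^2/\ell\big)\,\mathbf e^*F_\pm,$$

with $\mathbf e$ chosen as before. It gives $2CR^2/\ell\ge b$. But $R^2/\ell=O(bQ/\ell)=o(b)$. This contradiction proves (17), and hence $\Delta(t)\to0$.

### D. Density of states

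Let $I=[x_1,x_2]$, and let $a_I$ be the function $a$ for the potential $\psi\mathbf 1_I$. Expressing the transfer matrix across $I$ through $\phi_\pm$ gives

$$a\,a_I=m_{-,1}(x_2)m_{+,2}(x_1)-e^{2i\lambda|I|/\varepsilon}m_{+,1}(x_2)m_{-,2}(x_1).$$

By (17), $\varepsilon\log\|m_\pm(x)\|\le-(1\mp x)h+o(1)$. Since $h\le\operatorname{Im}\lambda$, both terms on the right have modulus at most $\exp[(-(2+|I|)h+o(1))/\varepsilon]$. So the nonnegative superharmonic functions $U_\varepsilon=-\varepsilon\log|a_I|$ satisfy $U_\varepsilon\ge|I|h-o(1)$ locally uniformly off $\Sigma$.

On the other hand, (8), (9) and $\Delta\to0$ give

$$\int_{\mathbb R}U_\varepsilon(u+iy)\,du\le\frac\pi2\int_I|\psi|^2dx\to\frac\pi2|I|.$$

The family $U_\varepsilon$ is thus bounded, and hence precompact, in $L^1_{\rm loc}$ [22]. Let $U$ be a superharmonic limit. Then $U\ge|I|h$, while $\int h(u+iy)\,du=\pi/2$ for $y\ge1$. It follows that $U=|I|h$ for $\operatorname{Im}\lambda>1$. By the minimum principle, the equality holds throughout $\mathbb C^+\setminus\Sigma$. Taking Laplacians gives (3), and Theorem 1(a) is proved.

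The inequality $|a|\le\|m_-\|\|m_+\|$ shows in addition that

$$\varepsilon\log\|m_\pm(x,t;\lambda)\|\to-(1\mp x)h(\lambda),\qquad\lambda\in\mathbb C^+\setminus\Sigma.$$

This limit is unchanged by bounded shifts of $t$, which expresses the zero spectral flux of the bound state condensate [6]. A plane wave has the same Weyl spectrum, but its normalised eigenfunctions vary in time at the rate $|\operatorname{Im}(\lambda\nu-\lambda^2)|/\varepsilon$, where $\nu\sim\lambda$ at infinity.

## IV. Confinement and Talbot revivals

### A. An energy bound for the mass

Put $x=1-\xi$ and $N=\lfloor Z\rfloor-1$, so that at most one eigenvalue has index larger than $N$. Let

$$B(\lambda)=\prod_{n=1}^N\frac{\lambda-\lambda_n}{\lambda-\bar\lambda_n},\qquad a_0=\frac aB,\qquad|a_0|\le1.$$

By (10), $m_-(\lambda_n)=g_nm_+(\lambda_n)$ with $g_n=(-1)^ne^{i\vartheta(n)+2ix\lambda_n/\varepsilon}$. Differentiating $a$, we obtain

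$$c_n:=\frac{g_n}{B'(\lambda_n)}=\varkappa(n)\,e^{-2i\xi\lambda_n/\varepsilon+i\vartheta(n)},\qquad\varkappa(z)=-\frac{i\varepsilon\nu^2a_0(\lambda)}{2\cos\theta+\varepsilon}.\tag{18}$$

The function $\varkappa$ is analytic, and $|\varkappa|\le|\nu|^2$.

We say that a complex measure $\varpi$, compactly supported in $\operatorname{Im}\lambda>\varepsilon^2$, *represents the solitons* if $\int H\,d\varpi=\sum_{n\le N}c_nH(\lambda_n)$ for every $H$ analytic in $\mathbb C^+$. A *test function* is a real $\frac12$-Hölder function $\Psi$ on the closed half-plane that vanishes on $\mathbb R$ and at infinity and has finite energy

$$\mathcal E(\Psi)=\frac1{2\pi}\iint_{\mathbb C^+}|\nabla\Psi|^2.$$

**Lemma 2.** *Let $0\le\xi\le2$, let $\varpi$ represent the solitons, and let $\Psi$ be a test function with Hölder constant at most $A$. If $\int e^{-2\xi\Psi/\varepsilon}d|\varpi|\le A/\varepsilon$, then*

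$$\int_{1-\xi}^2M_+(y,t)\,dy\le2\xi^2\mathcal E(\Psi)+C_A\,\varepsilon\log\frac1\varepsilon .$$

The proof is in Appendix B.

Take $\varpi=\sum c_n\delta_{\lambda_n}$ and $\Psi=h$. The integral in the hypothesis is at most $N$. Integration in the $\theta$-plane gives $\mathcal E(h)=\frac14$. This proves (7).

With $\xi=0$, (7) shows that no mass remains outside $[-1,1]$ in the limit. The second moment of a limit measure is $4\int_0^1\int_x^1M_+\,dy\,dx$, which is at most $2/3$ by (7). If (4) holds, the inner integral is $o((1-x)^2)$ near $x=1$, so the inequality is strict. Theorem 3 thus follows once (4) is proved.

### B. Resonant times

The freedom in the choice of $\varpi$ lets us use the phases. Let $r=p/b$ and $\varphi(z)=\vartheta(z)-\pi rz^2$. Let $\Pi$ be a rectangle in the strip $\frac12\le X\le N+\frac12$, symmetric about the real axis, with half-height between $1$ and $Z$ and vertical sides through half-integers. Suppose that

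$$\operatorname{dist}\big(\operatorname{Re}\varphi',\tfrac\pi b\mathbb Z\big)\ge\kappa>0\quad\text{on }\Pi.\tag{19}$$

The sequence $e^{i\pi rn^2}$ has period $2b$, so it equals $\sum_{k\bmod2b}\beta_ke^{i\pi kn/b}$ with $|\beta_k|\le1$. By (19), each $k$ can be chosen in its residue class so that $\kappa\le\operatorname{Re}\varphi'+\pi k/b\le2\pi-\kappa$ on $\Pi$. The residue theorem gives

$$\sum_{n\in\Pi}c_nH(\lambda_n)=\oint_{\partial\Pi}H\,\varkappa\,e^{-2i\xi\lambda/\varepsilon}\sum_k\beta_k\frac{e^{i\varphi+i\pi kz/b}}{e^{2\pi iz}-1}\,dz.$$

Each fraction is at most $Ce^{-\kappa|Y|}$ in modulus, because $\varphi$ is real on the real axis. Hence the point masses in $\Pi$ can be replaced by a measure on the image of $\partial\Pi$ satisfying

$$d|\varpi|\le Cb\,e^{2\xi\operatorname{Im}\lambda/\varepsilon-\kappa|Y|}\,|dz|.\tag{20}$$

Now let $t-rT\to\tau$. In the variable $w=z/T$ we have $\theta\to\arcsin w$ locally uniformly in $|\operatorname{Re}w|<1$. By (11),

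$$\varphi'=2\pi(t-rT)\sin\theta-2r\theta-\frac{4s\sin\theta}{2\cos\theta+\varepsilon}\ \longrightarrow\ \Omega(\theta)=2\pi\tau\sin\theta-2r(\theta+\tan\theta).$$

Since $(r,\tau)\ne(0,0)$, the analytic function $\Omega$ is not constant. So the compact set

$$\Sigma_0=\{0,i\}\cup\big\{i\cos\theta:\ 0<\theta<\tfrac\pi2,\ \Omega(\theta)\in\tfrac\pi b\mathbb Z\big\}$$

can accumulate only at $0$.

Fix $\gamma>0$. Points have zero capacity. Using logarithmic cut-offs, first at $0$ and then at the finitely many remaining points, we find a compactly supported Lipschitz test function $\Psi$ with $\mathcal E(\Psi)<\gamma$ that equals $\operatorname{Im}\lambda$ on an open neighbourhood $\mathcal U$ of $\Sigma_0$.

Cover $\Sigma\setminus\mathcal U$ by finitely many disjoint closed intervals that avoid $\Sigma_0$ and have their endpoints in $\mathcal U$. In the $w$-plane, thicken them to rectangles of small fixed half-height $y_0$. Multiply by $T$ and move the vertical sides to the nearest half-integers. For small $\varepsilon$, the resulting rectangles satisfy (19) with a fixed $\kappa$, and their vertical sides are mapped into $\mathcal U$. We make the replacement (20) in each of them.

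At the remaining eigenvalues and on the vertical sides, $\Psi=\operatorname{Im}\lambda$. On the horizontal sides $\kappa|Y|=2\kappa y_0/(\pi\varepsilon)$. This exceeds $2\xi(\operatorname{Im}\lambda-\Psi)/\varepsilon$ for all $\xi\le\xi_0$, with $\xi_0$ independent of $\varepsilon$. Lemma 2 therefore applies with $A$ independent of $\varepsilon$. Since $M_+$ is decreasing,

$$\frac\xi2\,\limsup_{\varepsilon\to0}M_+\Big(1-\frac\xi2,t\Big)\le2\gamma\xi^2\qquad(\xi\le\xi_0).$$

As $\gamma$ is arbitrary and $\psi$ is even, (4) follows. This completes the proofs of Theorems 1 and 3.

### C. Sharpness of the relaxation rate

Let $C\le t\le c/\varepsilon$, and use (19), (20) with $r=0$, $b=1$. By (11), $\vartheta''=2\pi s(1+O(\varepsilon))$ within distance $T/8$ of the interval $[T/4,T/2]$. This interval therefore contains at least $t/3$ points $X_j$ with $\vartheta'(X_j)\in\frac\pi2+\pi\mathbb Z$, spaced about $1/(2s)$ apart.

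Put $\varrho=1/(30s)$, which is at least $10$ if $c$ is small. Around each $X_j$ take a rectangle of half-height $\varrho$ whose vertical sides pass through half-integers at distances between $\varrho$ and $\varrho+1$ from $X_j$. These rectangles are disjoint and satisfy (19) with $\kappa=\pi/4$. We make the replacement (20) in each, and choose

$$\xi=\tfrac14,\qquad\Psi=h-\sum_j\Psi_j,\qquad\Psi_j=\tfrac\varepsilon2\big(\varrho-|z-X_j|\big)_+ .$$

The $\Psi_j$ are uniformly Lipschitz in $\lambda$ and vanish on the support of $\varpi$. On the contours, $2\xi(\operatorname{Im}\lambda-h)/\varepsilon\le\pi\xi|Y|=\kappa|Y|$. So Lemma 2 applies with an absolute constant $A$.

Near the $X_j$ we have $d\mu=\varepsilon\eta(2\eta+\varepsilon)^{-1}dX\ge\frac\varepsilon3dX$. Each $\Psi_j$ thus changes the energy by

$$-2\int\Psi_j\,d\mu+\mathcal E(\Psi_j)\le\Big(-\frac13+\frac18\Big)\varepsilon^2\varrho^2\le-\frac c{t^2}.$$

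Consequently $\mathcal E(\Psi)\le\frac14-c/t$, and

$$\int_{3/4}^1M_+(x,t)\,dx\le\frac1{32}-\frac ct+C\varepsilon\log\frac1\varepsilon.$$

At $t=0$ the integral equals $1/32$. This gives the lower bound in (6) and completes the proof of Theorem 2.

## V. Conclusions

The interacting dam break flows of the box problem evolve into a state with uniform mean intensity and the Weyl density of states. This answers the question of [3] about the long-time spectrum, in terms of the local density of states, throughout the range $1\ll t\ll\varepsilon^{-1}$ proposed there.

The upper end of that range is sharp. On the scale $\varepsilon^{-1}$ the soliton phases regain enough coherence to change the macroscopic profile at every rational multiple of $T$. Below $\varepsilon^{-3}$ there are no other revivals of the intensity profile. Our argument stops at that scale because the third differences of the phases become of order one.

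For the parameters of the long simulation in [3] ($q=1$, $L=25/33$, $\varepsilon=1/33$), one has $T\approx12.06$. That simulation thus extended to about $T/2$, and its highest wave, at $t=4.118$, occurred close to $T/3$. We do not know whether this is a coincidence.

Our results are macroscopic. We have not counted the genus, determined the amplitude statistics, or shown that the weak limit at a resonant time is unique. For $r>0$ the set $\Sigma_0$ is infinite, which suggests that the revived wave is described by a modulation solution with infinitely many bands.

## Appendix A: An uncertainty principle for quadratic phases

We prove Lemma 1.

*Reduction.* The sequence $\chi(n)=e^{i\pi pn(n-b)/b}$ has period $b$ and satisfies

$$\chi(m+n)=\chi(m)\chi(n)e^{2\pi ipmn/b}.\tag{A1}$$

Write $\Phi=\pi pz(z-b)/b+2\pi\beta z+\Phi_1$, with $\beta$ real and $\Phi_1'(z_0)=0$. Condition 3 gives $|\Phi_1'|\le\pi\delta/2$ on $S$, so $|e^{i\Phi_1}|\le e^{\pi\delta|Y|/2}$. We absorb this factor into $f_+$. Then $u_++u_-\le1-\delta/2$, and $f_-(n)=\chi(n)e^{2\pi i\beta n}f_+(n)$ for $n\ne0$.

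Let $\rho(z)=z/(3R)$ if $0\in S$, and $\rho=1$ otherwise. Put

$$g_\pm=\rho\,f_\pm\,e^{-\delta(z-z_0)^2/(8R)}.$$

These functions satisfy the same relation at all integers of $S$, and

$$|g_\pm|\le\exp\Big(-\frac{\delta(X-z_0)^2}{8R}+\Big(\pi u_\pm+\frac\delta8\Big)|Y|\Big).\tag{A2}$$

Let $S'$ be obtained from $S$ by moving its vertical sides inward to the nearest half-integers.

*Localisation of the spectra.* For $0\le y\le1$,

$$\hat g_\pm(y):=\sum_{n\in S'}g_\pm(n)e^{-2\pi iny}=\oint_{\partial S'}\frac{g_\pm(z)e^{-2\pi iyz}}{1-e^{-2\pi iz}}\,dz.$$

On $\partial S'$ the factor multiplying $g_\pm$ is at most $Ce^{-2\pi\min(y,1-y)|Y|}$. If $\min(y,1-y)\ge u_\pm/2+\delta/16$, then (A2) gives

$$|\hat g_\pm(y)|\le e_0:=CRe^{-\delta R/32}=CRe^{-Kb/32}.$$

So this bound holds outside an arc of $\mathbb R/\mathbb Z$ of length $u_\pm+\delta/8$. The two arcs have total length at most $1-\delta/4$.

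*The finite-dimensional step.* Fix $y$. For $k,l$ modulo $b$, put $A_k=\hat g_+(y+k/b)$ and $A'_l=\hat g_-(y+\beta+l/b)$. Let $d_+$ and $d_-$ be the numbers of these arguments lying in the respective arcs. If $K\ge8$, then $d_++d_-\le b-\delta b/4+2\le b$. After shifting $y$ by a multiple of $1/b$, we may assume that the exceptional $k$ are $0,\dots,d_+-1$.

We have $A'_l=\sum_k\hat\chi(l-k)A_k$, where $\hat\chi(k)=b^{-1}\sum_{n\bmod b}\chi(n)e^{-2\pi ikn/b}$. Let $pp'\equiv1\pmod b$. By (A1), $\hat\chi(k)=\hat\chi(0)/\chi(-p'k)$, and Parseval's identity gives $|\hat\chi(0)|=b^{-1/2}$. Using (A1) again,

$$|A'_l|=b^{-1/2}\Big|\sum_{k=0}^{b-1}\overline{\chi(p'k)}\,A_kw_l^k\Big|,\qquad w_l=e^{2\pi ip'l/b}.$$

The polynomial $\sum_{k<d_+}\overline{\chi(p'k)}A_kw^k$ is therefore at most $2be_0$ in modulus at $b-d_-\ge d_+$ distinct $b$-th roots of unity.

The product of the distances from one such root to all the others is $b$. Hence the Lagrange basis polynomials for any $d_+$ of these nodes are bounded by $2^{b-1}/b$ on the unit circle. Our polynomial, and so each of its coefficients, is bounded by $b2^be_0$. Since $y$ was arbitrary, $|\hat g_+|\le b2^be_0$ everywhere. Thus $|g_\pm(n)|\le b2^be_0$ for $n\in S'$.

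*Interpolation.* For $|z-z_0|\le2$,

$$\frac{g_\pm(z)}{\sin\pi z}=\sum_{n\in S'}\frac{(-1)^ng_\pm(n)}{\pi(z-n)}+\frac1{2\pi i}\oint_{\partial S'}\frac{g_\pm(\zeta)\,d\zeta}{(\zeta-z)\sin\pi\zeta}.$$

The integral is $O(e_0)$ by (A2), so $|g_\pm(z)|\le CRb2^be_0$. We divide by $\rho$, using the maximum principle on $|z-z_0|\le2$ if $|z_0|\le1$. Since $R\le b^2$,

$$|f_\pm(z_0)|\le Cb^7\,2^b\,e^{-Kb/32}.$$

This is at most $e^{-b}$ for a large absolute $K$. ∎

## Appendix B: A determinant estimate for the mass

We prove Lemma 2. Let $H^2$ be the Hardy space of $\mathbb C^+$, with $\|f\|^2=\frac1{2\pi}\int_{\mathbb R}|f|^2$ and reproducing kernel $i/(\lambda-\bar\zeta)$. We use the following elementary fact. If independent functionals on a Hilbert space have Gram matrix $\Gamma$, the least squared norm of a vector on which they take the values $\mathbf y$ is $\mathbf y^*\Gamma^{-1}\mathbf y$.

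### 1. Mass and a Gram determinant

Write $m_+(x,\lambda_n)=(u_n,w_n)^T$ for $n\le N$. The functionals $F\mapsto\det(F(\lambda_n),m_+(\lambda_n))$ on $H^2\otimes\mathbb C^2$ have Gram matrix

$$\Gamma_{mn}=\frac{u_m\bar u_n+w_m\bar w_n}{\eta_m+\eta_n}.$$

The Zakharov–Shabat system gives $\varepsilon\Gamma_x=2\mathbf u\mathbf u^*$. So $\Gamma$ increases to the Cauchy matrix $\Gamma_0=[(\eta_m+\eta_n)^{-1}]$ as $x\to\infty$. With $\Lambda=\operatorname{diag}(\eta_n)$ we have $\Lambda\Gamma+\Gamma\Lambda=\mathbf u\mathbf u^*+\mathbf w\mathbf w^*$, whence

$$\mathbf u^*\Gamma^{-1}\mathbf u+\mathbf w^*\Gamma^{-1}\mathbf w=2\sum\eta_n.$$

On $F=(1,0)^T-m_-$ the functionals take the values $w_n$. Pointwise, $\|F(\lambda)\|^2\le2\operatorname{Re}(1-m_{-,1})$. By (8) and (9), $F$ lies in $H^2\otimes\mathbb C^2$ with squared norm at most $M_-/(2\varepsilon)$. Thus $2\varepsilon\,\mathbf w^*\Gamma^{-1}\mathbf w\le M_-$, and

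$$M_+\le2-4\varepsilon\sum\eta_n+\varepsilon^2\partial_x\log\det\Gamma.$$

By monotonicity, $\sum\eta_n=\int_0^Z\cos\theta\,dz+O(1)=1/(2\varepsilon)+O(1)$. Integrating in $x$, we obtain

$$\int_x^2M_+\,dy\le\varepsilon^2\log\frac{\det\Gamma_0}{\det\Gamma(x)}+C\varepsilon.\tag{B1}$$

### 2. Removal of the radiation

Given $\mathbf y\in\mathbb C^N$, let $f,\tilde f\in H^2$ have least norm subject to $f(\lambda_n)=y_n$ and $\tilde f(\lambda_n)=g_ny_n$. Then $F=(fm_--\tilde fm_+)/B$ belongs to $H^2\otimes\mathbb C^2$ and has norm at most $\|f\|+\|\tilde f\|$. Also $\det(F,m_+)=a_0f$. With $D=\operatorname{diag}(a_0(\lambda_n))$ and $g=\operatorname{diag}(g_n)$, this gives

$$D^*\Gamma^{-1}D\le2\big(\Gamma_0^{-1}+g^*\Gamma_0^{-1}g\big).$$

Cauchy's inversion formula reads $(\Gamma_0^{-1})_{mn}=(\Gamma_0)_{mn}/\big(\overline{B'(\lambda_m)}B'(\lambda_n)\big)$. Taking determinants,

$$\frac{\det\Gamma_0}{\det\Gamma}\le\frac{2^N}{|\det D|^2}\det(1+\mathcal A^*\mathcal A),\qquad\mathcal A=\Gamma_0^{1/2}\operatorname{diag}(c_n)\,\Gamma_0^{1/2}.\tag{B2}$$

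On the real axis, $|a|^2=1-\nu^{-2}\sin^2(2\nu/\varepsilon)\ge\lambda^2/(1+\lambda^2)$. By the maximum principle, $a$ divided by its full Blaschke product has modulus at least $|\lambda/(\lambda+i)|$ in $\mathbb C^+$.

For $n\le N$ we have $\pi\le\pi(Z-n)\le2\eta_n^2/\varepsilon+\pi/2$, so $\eta_n\ge c\sqrt\varepsilon$. If $\lambda_{N+1}$ exists, then $\eta_N-\eta_{N+1}\ge c\varepsilon$. Hence $|a_0(\lambda_n)|\ge c\varepsilon^{3/2}$. The prefactor in (B2) therefore contributes $O(\varepsilon\log\frac1\varepsilon)$ to (B1).

### 3. The Coulomb gas bound

Let $p_k$ be the product of the $k$ largest singular values of $\mathcal A$, with $p_0=1$. Then $\det(1+\mathcal A^*\mathcal A)\le2^N\max_kp_k^2$.

The matrix $\mathcal A$ represents the bilinear form $\sum c_nf(\lambda_n)\tilde f(\lambda_n)=\int f\tilde f\,d\varpi$ in an orthonormal basis of the span of the reproducing kernels at the $\lambda_n$. Hence $p_k=|\det[\int f_i\tilde f_j\,d\varpi]_{i,j\le k}|$ for two orthonormal systems in $H^2$.

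For any orthonormal system, Bessel's inequality gives $|\det[f_i(\zeta_j)]|^2\le\mathcal K(\zeta_1,\dots,\zeta_k)$, where

$$\mathcal K=\det\Big[\frac i{\zeta_m-\bar\zeta_n}\Big]=\prod_m\frac1{2\operatorname{Im}\zeta_m}\,\exp\Big(-\sum_{m\ne n}G(\zeta_m,\zeta_n)\Big).$$

Andréief's identity now yields $p_k\le\int\mathcal K\prod_md|\varpi|(\zeta_m)$.

Spread a unit charge uniformly over the circle of radius $\varepsilon^2$ about each $\zeta_m$. Let $\mu_k$ be the total measure and $U$ its Green potential. Each self-energy equals $\log(2\operatorname{Im}\zeta_m/\varepsilon^2)$. Each mutual energy is at most $G(\zeta_m,\zeta_n)$, by superharmonicity. Therefore $\mathcal K\le\varepsilon^{-2k}e^{-\mathcal E(U)}$.

By the Hölder condition, Green's identity and the Cauchy–Schwarz inequality,

$$\frac{2\xi}\varepsilon\sum_m\Psi(\zeta_m)\le\frac{2\xi}\varepsilon\int\Psi\,d\mu_k+4Ak\le\frac{\xi^2}{\varepsilon^2}\mathcal E(\Psi)+\mathcal E(U)+4Ak.$$

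Combining these estimates,

$$p_k\le e^{\xi^2\mathcal E(\Psi)/\varepsilon^2}\Big(\varepsilon^{-2}e^{4A}\int e^{-2\xi\Psi/\varepsilon}d|\varpi|\Big)^k\le e^{\xi^2\mathcal E(\Psi)/\varepsilon^2}\big(Ae^{4A}\varepsilon^{-3}\big)^k.$$

Since $k\le N\le1/\varepsilon$, substitution into (B2) and (B1) proves the lemma. ∎
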